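\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\St}{\mathsf{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The elastic manifold with weakly critical disorder}
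\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the ground state of a four-dimensional elastic interface of side $L$ in a smooth Gaussian random potential whose variance is of order $1/\log L$. We prove that the renormalised correlator of the disorder converges to the solution of Fisher's functional renormalisation group equation, and that dimensional reduction holds, on the whole interval on which that solution is smooth. The range is sharp: at its endpoint and beyond, the mean-square response of the interface is infinite. This determines the logarithm of the Larkin length, including the constant. The proof closes the evolution on a logarithmic scale by Gaussian integration by parts, controls avalanches through a comparison principle, and identifies the limit as a Wild sum over binary trees.
\end{abstract}

\setcounter{tocdepth}{2}
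\tableofcontents

\section{Introduction}

The subject of this paper is the minimiser $u^w\in\RR^\Lambda$ of the random energy
\begin{equation}\label{e:H}
H^w(u)=\frac12\sum_{x\sim y}(u_x-u_y)^2+\frac1{2L^2}\sum_x(u_x-w)^2+\lambda\sum_xV_x(u_x)\,,\qquad \Lambda=(\ZZ/L\ZZ)^4\,.
\end{equation}
The first sum runs over edges, $w\in\RR$ is the centre of a confining parabola, and $\lambda>0$. The $V_x$ are independent centred stationary Gaussian processes on $\RR$, with
\[
\EE[V_x(u)V_x(0)]=R(u)=\int\cos(qu)\,\nu(\mathrm dq)\,,\qquad \fg:=R''''(0)=\int q^4\,\nu(\mathrm dq)\in(0,\infty)\,,
\]
for a finite even measure $\nu$. Examples are $R(u)=e^{-u^2/2}$ and $R(u)=\cos u$. The covariance of the random force is $\Delta:=-R''$, and we set $\fd:=\Delta(0)$.

Dimension four is critical for \eqref{e:H}. In dimension $d$, lifting the interface by an amount of order one on a box of side $r$ costs elastic energy $r^{d-2}$ and changes the potential energy by about $\lambda r^{d/2}$. These powers agree when $d=4$. The height is not rescaled in this comparison, so the entire function $\Delta$ is marginal.

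The energy \eqref{e:H} is the standard model of a pinned elastic medium. Perturbation theory predicts, to all orders, that the height fluctuates as if $V_x$ were linear \cite{Lar,EL,PS}. This is called \emph{dimensional reduction}. Fisher \cite{Fis} explained why it must fail on large scales. He predicted that the effective force correlator at scale $r$ evolves, in the variable $t=\lambda^2\log r/(8\pi^2)$, by the \emph{functional renormalisation group} equation
\begin{equation}\label{e:FRG}
\partial_t\Delta_t(w)=-\tfrac12\,\partial_w^2\big(\Delta_t(w)-\Delta_t(0)\big)^2\,,\qquad\Delta_0=\Delta\,.
\end{equation}
The second derivative of $\Delta_t$ at the origin blows up at time
\[
T_c:=\frac1{3\fg}\,,
\]
and the corresponding scale is the \emph{Larkin length}. A large body of physics rests on \eqref{e:FRG}, see the review \cite{Wie}. To our knowledge, it has not been derived from a microscopic model on any time interval.

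We work in the \emph{weak coupling} regime
\begin{equation}\label{e:weak}
\lambda\to0\,,\qquad\frac{\lambda^2\log L}{8\pi^2}\to T\in(0,\infty)\,.
\end{equation}
Following \cite{LD,MLW}, the renormalised correlator is defined from the centre of mass of the ground state:
\[
\Delta^{\lambda,L}(w):=\lambda^{-2}\,\EE[m(w)m(0)]\,,\qquad m(w):=L^{-4}\sum_x(u^w_x-w)\,.
\]
Our main result is the following. The notion of smooth solution is given in Definition~\ref{d:smooth}.

\begin{theorem}\label{t:main}
Equation \eqref{e:FRG} has a unique smooth solution on $[0,T_c)$. If \eqref{e:weak} holds with $T<T_c$, then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Delta^{\lambda,L}\to\Delta_T$ locally uniformly.
\item For $w_1,\dots,w_n\in\RR$, the vector $(u_0^{w_1},\dots,u_0^{w_n})$ converges in law, with its second moments, to $(B^1_T,\dots,B^n_T)$. Here $B$ is the continuous martingale with $B^i_0=w_i$ and
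\[
\mathrm d\langle B^i,B^j\rangle_s=\Delta_{T-s}(B^i_s-B^j_s)\ud s\,.
\]
In particular, $u^0_0$ converges to a centred Gaussian variable of variance $\fd T$.
\end{enumerate}
\end{theorem}

The last assertion is dimensional reduction. The nonlinearity is nevertheless visible in the limit, through the dependence on $w$. The threshold $T_c$ belongs to the model and not to the method:

\begin{theorem}\label{t:sharp}
Under \eqref{e:weak},
\[
\lim_{w\downarrow0}\,\liminf_{\lambda\to0}\frac{\EE|u^w_0-u^0_0|^2}{w^2}=
\begin{cases}(1-T/T_c)^{-1/3}&\text{if }T<T_c\,,\\ \infty&\text{if }T\ge T_c\,.\end{cases}
\]
Moreover, if $T\ge T_c$, then
\begin{equation}\label{e:rough}
\lim_{w\downarrow0}\,\liminf_{\lambda\to0}\frac1{w^3}\int_0^w\big(\fd-\Delta^{\lambda,L}(w')\big)\ud w'=\infty\,.
\end{equation}
\end{theorem}

By \eqref{e:rough}, for $T\ge T_c$ no limit point of $\Delta^{\lambda,L}$ is a $C^2$ function with value $\fd$ at the origin. In this sense the Larkin length is
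\[
L_c=\exp\Big(\frac{8\pi^2+o(1)}{3R''''(0)\,\lambda^2}\Big)\,.
\]
Fisher's theory also predicts that, after $T_c$, the limit is a solution of \eqref{e:FRG} with a cusp at the origin. We do not prove this, and we do not determine the growth of the height at fixed $\lambda$.

The closest rigorous work on \eqref{e:H} is that of Dembin, Elboim, Hadas and Peled \cite{DEHP}. For a general class of potentials they prove that the ground state delocalises in dimension four, with fluctuations smaller than any power of $L$. Their bounds do not identify a limit. A Larkin threshold has been located when the dimension of the \emph{target} space tends to infinity, by Ben Arous, Bourgade and McKenna \cite{BBM} and by Ben Arous and Kivimae \cite{BK}. Rigorous forms of dimensional reduction for stochastic elliptic equations with additive noise appear in \cite{KLP,ADG}. Finally, the linearisation of \eqref{e:H} is a four-dimensional Anderson Hamiltonian. For white noise potentials, Gabriel and Rosati \cite{GR} found the weak coupling limit of each term in its perturbative expansion. Deng and Shen \cite{DS} obtained the limit of the Green's function itself, for sufficiently small coupling. The problem treated here is nonlinear and non-convex, its coupling is a function, and the result covers the whole subcritical range.

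The regime \eqref{e:weak} is modelled on the one in the work of Gabriel, Rosati and Zygouras \cite{GRZ} on the two-dimensional Allen--Cahn equation with white noise datum. They show that, at logarithmically weak coupling, the nonlinearity acts at every scale only through its Gaussian projection. These projections accumulate to a closed equation in logarithmic time, which is solved by a series over trees, while a comparison principle controls what the series leaves out. Castillo and Dunlap \cite{CD} later worked directly with the closed equation, and removed the smallness assumption on the coupling. The description of a point value by a martingale indexed by scales goes back to Dunlap and Gu \cite{DG}.

A similar closure holds for \eqref{e:H}, where the closed equation is \eqref{e:FRG}. The new obstacle is that the ground state jumps as $w$ varies, in so-called avalanches, and a power series cannot see such jumps. We therefore expand only the limiting equation in trees. The Gaussian projection is instead computed by an exact integration by parts formula, which remains valid across jumps. Its error terms involve the infinitesimal response of the ground state. The comparison principle bounds them by the \emph{third} moment of the response to a tilt of order one. This cubic gain closes a stability estimate for as long as \eqref{e:FRG} is smooth, much as in weak--strong uniqueness for conservation laws \cite{Daf}. The two structural properties of \eqref{e:H} that we use are classical: statistical tilt symmetry \cite{SVBO}, and the ordering of ground states, a static version of Middleton's no-passing rule \cite{Mid}.

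The same formula shows that dimensional reduction is always an upper bound. Let $A$ be the operator with $\langle v,Av\rangle=\sum_{x\sim y}(v_x-v_y)^2+L^{-2}\sum_xv_x^2$, and let $G=A^{-1}$.

\begin{proposition}\label{p:upper}
For all $\lambda>0$ and $L\ge3$, we have $\EE|u_0^0|^2\le\fd\lambda^2\sum_xG(0,x)^2\le C\fd\lambda^2\log L$.
\end{proposition}

\subsection*{Outline of the paper}
Section~\ref{s:wild} treats equation \eqref{e:FRG} and its diffusion. In Section~\ref{s:main} we state the two key steps, Propositions~\ref{p:prop} and~\ref{p:closure}, and deduce the theorems from them. Section~\ref{s:tools} computes the contribution of a single scale. Section~\ref{s:stable} proves the two propositions. The Appendix contains heat kernel bounds and the proof of the integration by parts formula.

\subsection*{Notation}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $\ell^2(\Lambda)$, and $B(z,r)$ for Euclidean balls in $\Lambda$. A real number is identified with a constant function on $\Lambda$. The letter $\Delta$ never denotes a Laplacian. Limits and $o(1)$ terms refer to an arbitrary sequence satisfying \eqref{e:weak}, unless stated otherwise. Constants $c,C$ do not depend on $\lambda$ or $L$.

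\section{Trees, Wild expansion and the flow equation}\label{s:wild}

\subsection{Wild expansion}

Put $\mu_0=q^2\nu(\mathrm dq)$. This measure has Fourier transform $\Delta$, mass $\fd$ and second moment $\fg$.

\begin{definition}\label{d:smooth}
A \emph{smooth solution} of \eqref{e:FRG} on $[0,t_0]$ is a family $\Delta_t(w)=\int\cos(qw)\mu_t(\mathrm dq)$ that satisfies \eqref{e:FRG} in time-integrated form. Here $(\mu_t)$ is a weakly continuous family of even non-negative measures of mass $\fd$, starting from $\mu_0$, for which $g_t:=\int q^2\ud\mu_t$ is bounded.
\end{definition}

For such a solution, $y_t:=\fd-\Delta_t$ satisfies
\begin{equation}\label{e:y}
0\le y_t(w)\le\tfrac12g_tw^2\,,\qquad|y_t'(w)|\le g_t|w|\,,\qquad|y_t''(w)|\le g_t\,,
\end{equation}
and $y_t''(0)=g_t$. In Fourier variables \eqref{e:FRG} becomes
\begin{equation}\label{e:coag}
\partial_t\mu_t=\tfrac12q^2\,\mu_t*\mu_t-\fd\,q^2\mu_t\,.
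\end{equation}
We index its Wild expansion \cite{Wil} by finite planar binary trees. For the one-vertex tree $\bullet$, and for the tree $[\tau_1\tau_2]$ obtained by joining two trees to a new root, set
\[
\mu_t^\bullet=e^{-\fd q^2t}\mu_0\,,\qquad\mu_t^{[\tau_1\tau_2]}=\frac12\int_0^tq^2e^{-\fd q^2(t-s)}\,\mu_s^{\tau_1}*\mu_s^{\tau_2}\ud s\,.
\]
The comparison with the minimal solution used below is familiar from coagulation equations \cite{Nor}.

\begin{lemma}\label{l:wild}
A smooth solution on $[0,t_0]$ is given by $\mu_t=\sum_\tau\mu_t^\tau$, and is therefore unique. Moreover $t_0<T_c$ and $g_t=\fg/(1-t/T_c)$.
\end{lemma}

\begin{proof}
Let $\bar\mu_t=\sum_\tau\mu^\tau_t$. Duhamel's formula for \eqref{e:coag} and induction on the height of the trees give $\bar\mu_t\le\mu_t$. By monotone convergence $\bar\mu$ satisfies the same Duhamel formula, and hence \eqref{e:coag}. The measure $\pi_t=\mu_t-\bar\mu_t$ is non-negative and even, and $\mu*\mu-\bar\mu*\bar\mu=\pi*(\mu+\bar\mu)$. For even measures,
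\[
\int q^2\ud(\pi*\kappa)=\kappa(\RR)\int q^2\ud\pi+\pi(\RR)\int q^2\ud\kappa\,.
\]
Since $\mu+\bar\mu$ has mass at most $2\fd$ and second moment at most $2g_t$, we obtain $\pi_t(\RR)\le\int_0^tg_s\pi_s(\RR)\ud s$. Thus $\pi=0$.

Next, $y_t=y_0+\int_0^t((y_s')^2+y_sy_s'')\ud s$. Divide by $w^2/2$ and let $w\to0$. By \eqref{e:y} and dominated convergence, $g_t=\fg+3\int_0^tg_s^2\ud s$, which gives the remaining claims.
\end{proof}

Existence on $[0,T_c)$ will come out of the proof of Theorem~\ref{t:main}.

\subsection{The associated diffusion}

Suppose that a smooth solution exists on $[0,t_0]$. The matrix $(\Delta_t(x_i-x_j))_{i,j\le n}$ is non-negative definite, with uniformly bounded second derivatives in $x$. Its square root is therefore Lipschitz \cite[Theorem 5.2.3]{SV}. Consequently, for $t\le t_0$, the martingale problem for
\[
\mL_{t-s}\,,\quad s\in[0,t]\,,\qquad\text{where}\quad\mL_t:=\frac12\sum_{i,j}\Delta_t(x_i-x_j)\,\partial_{ij}\,,
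\]
is well posed. Let $B$ be its solution started at $\bw\in\RR^n$, and put $\mT_tf(\bw)=\EE f(B_t)$. If $f$ is Lipschitz, then $\mT_tf$ is Lipschitz uniformly in $t\le t_0$, and it is continuous in $t$.

We will measure differences with the function
\[
\omega(w):=\frac{|w|^3}{1+w^2}\,,\qquad\tfrac12\min(|w|^3,|w|)\le\omega(w)\le\min(|w|^3,|w|)\,.
\]
It is Lipschitz and increasing in $|w|$, and $\omega(Kw)\le K^3\omega(w)$ for $K\ge1$.

\begin{lemma}\label{l:diff}
Let $n=2$, $D_s=B^2_s-B^1_s$ and $D_0=w$. Then
\[
\EE\,\omega(D_t)\le\frac{2\,\omega(w)}{1-t/T_c}\,.
\]
If $0\le f(x)\le x^2$, with equality near the origin, then $w^{-2}\EE f(D_t)\to(1-t/T_c)^{-1/3}$ as $w\to0$.
\end{lemma}

\begin{proof}
We have $\mathrm d\langle D\rangle_s=2y_{t-s}(D_s)\ud s$. By \eqref{e:y}, $D=w\exp(N-\frac12\langle N\rangle)$ for a martingale $N$ with $\mathrm d\langle N\rangle_s\le g_{t-s}\ud s$. Since $\exp(3\int_0^tg_s\ud s)=(1-t/T_c)^{-1}$, this gives $\EE|D_t|=|w|$ and $\EE|D_t|^3\le|w|^3/(1-t/T_c)$. The first claim follows.

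As $w\to0$, we have $D\to0$ uniformly in probability, so $\langle N\rangle_t\to\int_0^tg_s\ud s$ in probability. All moments of $D_t/w$ are bounded. Hence $w^{-2}\EE f(D_t)\to\exp(\int_0^tg_s\ud s)=(1-t/T_c)^{-1/3}$.
\end{proof}

\section{Outline and proof of the main results}\label{s:main}

\subsection{From ground states to stable scales}

We need to compare ground states that see the same disorder in a ball but different surroundings. A \emph{system} is a deterministic pair $\alpha=(S,s)$, with $S\subset\Lambda$ and $s\in\RR^\Lambda$. Its energy is
\[
H^\alpha(v)=\tfrac12\langle v,Av\rangle+\lambda\sum_{x\in S}V_x(v_x+s_x)\,.
\]
Let $\mE^\alpha$ be the minimum, let $v^\alpha$ be the minimiser, and put $U^\alpha=v^\alpha+s$. All systems are built from the same $V$, and $u^w=U^{(\Lambda,w)}$. For $h\in\RR^\Lambda$ we write $\alpha+h=(S,s+h)$.

To $t\in[0,T)$ we associate a length and an averaging kernel,
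\[
r_t=\exp(8\pi^2t/\lambda^2)\,,\qquad k_t^z=e^{-(r_t^2-1)A}\delta_z\ge0\,.
\]
The \emph{coarse fields} are
\[
W^\alpha_t(z)=\langle k^z_t,v^\alpha\rangle\,,\qquad X^\alpha_t(z)=s_z+W^\alpha_t(z)\,.
\]
Note that $X_0^\alpha(z)=U^\alpha_z$.

From now on, systems and lattice points may depend on $\lambda$. Times, test functions and the parameters $a,\delta,\Gamma,K$ are fixed. A limit that holds for every sequence of points holds uniformly in the point, and we use this without comment. The next lemma is proved in Section~\ref{s:tools}.

\begin{lemma}\label{l:apriori}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every system has almost surely a unique minimiser, and $\EE v^\alpha=0$. If $Ah\ge0$, then $U^{\alpha+h}\ge U^\alpha$ almost surely, and so $\EE|U^{\alpha+h}_x-U^\alpha_x|=h_x$.
\item The variables $W_t^\alpha(z)$ are bounded in $L^2$, uniformly in $t$. For $0\le t\le t'<T$,
\[
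\EE|W^\alpha_t(z)-W^\alpha_{t'}(z)|^2\le\fd(t'-t)+o(1)\,,\qquad\EE|W^\alpha_t(z)|^2\le\fd(T-t)+o(1)\,.
\]
\item For every $S\neq\emptyset$ there is an even non-negative measure $\mu^S$, of mass at most $\fd$, with
\[
\int\frac{\sin qw}q\,\mu^S(\mathrm dq)=-\frac1{|S|}\sum_{x\in S}\EE R'\big(U_x^{(S,w)}-U_x^{(S,0)}\big)\,.
\]
The Fourier transform of $\mu^\Lambda$ is $\Delta^{\lambda,L}$.
\end{enumerate}
\end{lemma}

\begin{definition}
A system $(S,s)$ is \emph{$t$-regular at $z$} if $s_z$ is bounded and, for every $t'\in[0,t)$, we have $B(z,r_{t'})\subset S$ for small $\lambda$ and $\sup_{x\in B(z,r_{t'})}|s_x-s_z|\to0$.

A \emph{weight at time $t$} is a random variable $\Theta=\theta(W^{\beta_1}_{t_1}(z_1),\dots,W^{\beta_l}_{t_l}(z_l))$, where $l$ and the times $t_j\in[t,T)$ are fixed. The systems $\beta_j$ and the points $z_j$ are arbitrary. The function $\theta$ may depend on $\lambda$, but is uniformly bounded and uniformly Lipschitz.
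\end{definition}

Both properties persist when $t$ is decreased, and a product of weights is a weight. Testing against weights will play the role of conditioning on the scales above $r_t$. For $\delta\ge0$ put $\omega_\delta(w)=\omega(\sqrt{w^2+\delta^2})$.

\begin{definition}
Property $\St(t,\Gamma,\delta)$ holds if
\[
\EE\big[\Theta\,\omega(U_z^{\alpha_2}-U_z^{\alpha_1})\big]\le\Gamma\,\EE\big[\Theta\,\omega_\delta\big(X_t^{\alpha_2}(z)-X_t^{\alpha_1}(z)\big)\big]+o(1)
\]
for all $z$, all systems $\alpha_1,\alpha_2$ that are $t$-regular at $z$, and all weights $\Theta\ge0$ at time $t$.
\end{definition}

For $\delta=0$, this says that two ground states whose coarse fields are close are themselves close. Property $\St(0,1,0)$ is a tautology. The proof alternates between the following two statements. The first extends stability by a short time, at the price of doubling the constant.

\begin{proposition}\label{p:prop}
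There is $c>0$, depending only on $R$, with the following property. If $\St(t_0,\Gamma,0)$ holds with $\Gamma\ge1$, then $\St(t,2\Gamma,0)$ holds for all $t\in[t_0,t_0+c/\Gamma]$ with $t<T$.
\end{proposition}

The second shows that stability, with any constant, forces the Gaussian closure.

\begin{proposition}\label{p:closure}
Let $t_0\in(0,T)$, and suppose that for some $\Gamma$ property $\St(t,\Gamma,0)$ holds for all $t\le t_0$. Then \eqref{e:FRG} has a smooth solution on $[0,t_0]$. Let $t\le t_0$, let $\alpha_1,\dots,\alpha_n$ be $t$-regular at $z$, and write $\bU=(U_z^{\alpha_i})_i$ and $\bX_t=(X^{\alpha_i}_t(z))_i$. For every Lipschitz $f$ and every weight $\Theta$ at time $t$,
\begin{equation}\label{e:markov}
\EE\big[\Theta\,\big(f(\bU)-\mT_tf(\bX_t)\big)\big]\to0\,.
\end{equation}
For $f(x_1,x_2)=R'(x_2-x_1)$ we have
\begin{equation}\label{e:TR}
\mT_tf(0,w)=-\int_0^w\Delta_t(w')\ud w'\,.
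\end{equation}
\end{proposition}

Once the closure is known, the stability constant can be read off from the limiting diffusion. This resets the constant after each step, and is the reason why the iteration reaches $T_c$.

\subsection{Proof of Theorems \ref{t:main} and \ref{t:sharp}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For the moment let $T$ be arbitrary. Fix $t_*<\min(T,T_c)$ and put $\Gamma_*=2/(1-t_*/T_c)$. Suppose that $\St(t,\Gamma,0)$ holds for all $t\le t_0$, with some $\Gamma$ and some $t_0\in[0,t_*]$. Then $\St(t_0,\Gamma_*,0)$ holds. This is clear for $t_0=0$, and otherwise follows from Lemma~\ref{l:diff} and \eqref{e:markov} with $f=\omega(x_2-x_1)$. Proposition~\ref{p:prop} now extends stability by the fixed amount $c/\Gamma_*$. After finitely many steps we reach $t_*$. Thus
\begin{equation}\label{e:range}
\text{\eqref{e:markov} and \eqref{e:TR} hold for every $t<\min(T,T_c)$.}
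\end{equation}
Applying this with $T=T_c$, and using Lemma~\ref{l:wild}, we obtain a unique smooth solution on $[0,T_c)$.

Now let $T<T_c$. The systems $(\Lambda,w_i)$ are $t$-regular at $0$ for all $t<T$. By \eqref{e:markov} with $\Theta=1$ and Lemma~\ref{l:apriori}(ii),
\[
\limsup\big|\EE f(u_0^{w_1},\dots,u_0^{w_n})-\mT_tf(\bw)\big|\le C\sqrt{T-t}
\]
for Lipschitz $f$. Letting $t\uparrow T$ gives convergence in law. Each $B^i$ is a Brownian motion with variance $\fd$ per unit time, and $\limsup\EE|u_0^{w_i}-w_i|^2\le\fd T$ by Lemma~\ref{l:apriori}(ii). So the squares $|u_0^{w_i}|^2$ are uniformly integrable, and (ii) follows.

By (ii), Lemma~\ref{l:apriori}(iii), translation invariance and \eqref{e:TR}, which extends to $t=T$ by continuity,
\[
\int\frac{\sin qw}q\,\mu^\Lambda(\mathrm dq)\to\int\frac{\sin qw}q\,\mu_T(\mathrm dq)\qquad\text{for all }w\,.
\]
The integrand vanishes as $|q|\to\infty$, so every vague limit point of $\mu^\Lambda$ equals $\mu_T$. Since $\mu^\Lambda(\RR)\le\fd=\mu_T(\RR)$, no mass is lost and the convergence is weak. This proves (i).
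\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
For $T<T_c$, combine Theorem~\ref{t:main}(ii) with Lemma~\ref{l:diff}. Let $T\ge T_c$ and $K\ge1$, and choose $t<T_c$ with $(1-t/T_c)^{-1/3}>K$. Let $f(x)=x^2$ for $|x|\le1$ and $f(x)=2|x|-1$ otherwise. In the notation of Lemma~\ref{l:diff}, let $F(b)=\EE f(D_t)$ for $D_0=b$.

By that lemma there is $\delta\in(0,1)$ with $F(b)\ge Kb^2$ for $|b|\le\delta$. By Jensen's inequality, $F(b)\ge f(b)\ge\delta|b|$ for $|b|\ge\delta$. Let $\Psi$ be the convex $C^1$ function that equals $Kb^2$ for $|b|\le\delta/(2K)$ and is affine on either side of this interval. Then $\Psi(b)\le\min(Kb^2,\delta|b|)\le F(b)$.

Put $J=u^w_0-u^0_0$ and $M=X_t^{(\Lambda,w)}(0)-X_t^{(\Lambda,0)}(0)$. Both have mean $w$, and $J\ge0$. By \eqref{e:range} and Jensen's inequality,
\[
\EE f(J)=\EE F(M)+o(1)\ge\Psi(w)+o(1)=Kw^2+o(1)\,,\qquad0<w\le\delta/(2K)\,.
\]
Since $f(J)\le J^2$ and $K$ is arbitrary, the first claim follows.

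For the second, note that $\int_0^by_0=\fd b+R'(b)$ is positive for $b>0$. It is asymptotic to $\fg b^3/6$ at zero and to $\fd b$ at infinity. Hence, by Lemma~\ref{l:apriori}(iii) and the Cauchy--Schwarz inequality,
\[
\int_0^w(\fd-\Delta^{\lambda,L})=\EE[\fd J+R'(J)]\ge c\,\EE\min(J^3,J)\ge c\,\frac{(\EE\min(J^2,J))^2}{\EE J}\ge\frac c4K^2w^3+o(1)\,.\qedhere
\]
\end{proof}

\section{Tilts, avalanches and the contribution of one scale}\label{s:tools}

\subsection{Tilt symmetry and integration by parts}

The processes $V_x$ have $C^1$ versions, and
\[
\mathcal N:=1+\max_x\sup_u\frac{|V_x(u)|+|V_x'(u)|}{1+|u|}
\]
has moments of all orders, by stationarity and Fernique's theorem. Comparison with $v=0$ shows that minimisers exist and have norm at most a multiple of $\mathcal N$. The multiple depends on $\lambda$, $L$ and $s$. We use this bound only to justify limits at fixed $\lambda$ and $L$.

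For $h\in\RR^\Lambda$, let $\vartheta_h$ replace each $V_x$ by $V_x(\cdot+h_x)$. This map preserves the law of $V$, and
\[
\mE^{\alpha+h}=\mE^\alpha\circ\vartheta_h\,,\qquad v^{\alpha+h}=v^\alpha\circ\vartheta_h\,.
\]

\begin{proof}[Proof of Lemma~\ref{l:apriori}(i)]
In the variable $U=v+s$, the energy is
\[
\tfrac12\langle U,AU\rangle-\langle As,U\rangle+\lambda\sum_{x\in S}V_x(U_x)+\tfrac12\langle s,As\rangle\,.
\]
So $\mE^{(S,s)}-\frac12\langle s,As\rangle$ is concave in $s$, and $-AU$ is a supergradient for every minimiser $U$. A concave function is differentiable almost everywhere. By Fubini's theorem and tilt symmetry, ours is almost surely differentiable at any given $s$. Hence the minimiser is unique, and
\begin{equation}\label{e:grad}
\partial_{s_x}\mE^\alpha=-(Av^\alpha)_x=\lambda V_x'(U^\alpha_x)\mathbf 1_{x\in S}\,,
\end{equation}
where the second equality is the Euler--Lagrange equation. Since $\EE\mE^{(S,s)}$ does not depend on $s$, we get $\EE v^\alpha=0$.

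Let $Ah\ge0$, $U=U^\alpha$ and $U'=U^{\alpha+h}$. The off-diagonal entries of $A$ are non-positive. So, with the energies written as functions of $U$,
\[
H^{\alpha+h}(U\vee U')+H^\alpha(U\wedge U')\le H^{\alpha+h}(U')+H^\alpha(U)-\langle Ah,(U-U')_+\rangle\,.
\]
Thus $U\vee U'$ is also a minimiser for $\alpha+h$, and $U\le U'$ by uniqueness.
\end{proof}

The next formula computes the Gaussian projection of the pinning force. It holds in the presence of avalanches, whose contribution cancels because $R'$ is odd. The proof is in Appendix~\ref{a:ibp}.

\begin{lemma}\label{l:ibp}
Let $\alpha=(S,s)$ and $\beta_j=(S_j,s^j)$, $j\le l$, be systems. Let $\Phi\in C^1(\RR^l)$ have bounded gradient, and evaluate it at $(\mE^{\beta_1},\dots,\mE^{\beta_l})$. For $x\in S$,
\[
\EE\big[V_x'(U^\alpha_x)\,\Phi\big]=\lambda\sum_{j\,:\,x\in S_j}\EE\big[\partial_j\Phi\;R'(U_x^\alpha-U_x^{\beta_j})\big]\,.
\]
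\end{lemma}

We want to apply this to functions of linear statistics $F_j=\langle\phi_j,v^{\beta_j}\rangle$, with $\phi_j\ge0$. These are discontinuous in $V$, so we replace them by difference quotients of energies. By \eqref{e:grad},
\begin{equation}\label{e:moll}
F_j^\ve:=\frac{\mE^{\beta_j}-\mE^{\beta_j+\ve G\phi_j}}\ve=\frac1\ve\int_0^\ve F_j\circ\vartheta_{bG\phi_j}\ud b\,.
\end{equation}
Lemma~\ref{l:apriori}(i) gives $\EE|F_j^\ve-F_j|\le\ve\langle\phi_j,G\phi_j\rangle$. So $F_j^\ve\to F_j$ in every $L^p$, $p<\infty$, as $\ve\to0$ with $\lambda$ and $L$ fixed. For $\psi\in\RR^\Lambda$, Lemma~\ref{l:ibp} and \eqref{e:grad} yield
\begin{equation}\label{e:stein}
\EE\big[\langle\psi,Av^\alpha\rangle\,\Phi(F^\ve)\big]=\lambda^2\sum_j\sum_{x\in S\cap S_j}\psi_x\,\EE\bigg[\partial_j\Phi(F^\ve)\,\frac1\ve\int_{U_x^{\beta_j}}^{U_x^{\beta_j+\ve G\phi_j}}\Delta(u-U^\alpha_x)\ud u\bigg]\,.
\end{equation}
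The interval of integration is positively oriented and has mean length $\ve(G\phi_j)_x$. Also $|\Delta|\le\fd$. Hence the $j$-th term is bounded in absolute value by
\begin{equation}\label{e:steinbd}
\fd\lambda^2\,\|\partial_j\Phi\|_\infty\sum_{x\in S}|\psi_x|\,(G\phi_j)_x\,.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:apriori}(ii), (iii) and Proposition~\ref{p:upper}]
Take $\psi=G\phi$ and $\Phi(F)=\langle\phi,v^\alpha\rangle$, and let $\ve\to0$. For $\phi\ge0$ this gives
\begin{equation}\label{e:var}
\EE\langle\phi,v^\alpha\rangle^2\le\fd\lambda^2\sum_{x\in S}(G\phi)_x^2\,.
\end{equation}
With $\phi=\delta_0$ and Lemma~\ref{l:heat}, we obtain Proposition~\ref{p:upper}.

Next take $\psi=Gk_t^z-Gk_{t'}^z$, which is non-negative, and $\Phi(F)=W_t^\alpha(z)-W_{t'}^\alpha(z)$. Then
\[
\EE|W_t^\alpha(z)-W_{t'}^\alpha(z)|^2\le\fd\lambda^2\big(\|Gk_t^z\|^2-\|Gk^z_{t'}\|^2\big)\,.
\]
By Lemma~\ref{l:heat}, $\lambda^2\|Gk^z_t\|^2$ decreases in $t$ and converges to $T-t$. Together with \eqref{e:var}, this proves (ii).

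For (iii), let $Q^w=\partial_w\mE^{(S,w)}=-L^{-2}\sum_xv_x^{(S,w)}$. This process is stationary in $w$, and it is continuous in $L^2$ by (i) and the moment bounds. By Bochner's theorem, $\EE[Q^0Q^w]/(\lambda^2|S|)$ is the Fourier transform of an even non-negative measure $\mu^S$. For $S=\Lambda$ this function is $\Delta^{\lambda,L}$. By \eqref{e:grad} and Lemma~\ref{l:ibp},
\[
\int_0^w\EE[Q^0Q^{w'}]\ud w'=\EE\big[Q^0(\mE^{(S,w)}-\mE^{(S,0)})\big]=-\lambda^2\sum_{x\in S}\EE R'\big(U_x^{(S,w)}-U_x^{(S,0)}\big)\,.
\]
This is the stated identity. By (i), its right-hand side is at most $\fd\lambda^2|S||w|$ in absolute value, which bounds the mass of $\mu^S$.
\end{proof}

\subsection{Coarse fields are slow variables}

Given $t\in(0,T)$ and $z$, define
\begin{equation}\label{e:phi}
k=k_t^z\,,\qquad\gamma_t=\langle k,Gk\rangle\,,\qquad\varphi=Gk/\gamma_t\,.
\end{equation}
Then $A\varphi\ge0$ and $\langle k,\varphi\rangle=1$. By Lemma~\ref{l:heat}, $0\le\varphi\le C$ and $|\varphi_x-\varphi_y|\le C|x-y|/r_t$. Thus $\varphi$ is a tilt of order one at scale $r_t$, to which the ground state responds monotonically.

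\begin{lemma}\label{l:slow}
Fix $t\in(0,T)$, $b\ge0$ and $K>0$. The following limits hold in $L^1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $t'\in[t,T)$ and arbitrary $\beta$ and $z'$, we have $W_{t'}^\beta(z')\circ\vartheta_{b\varphi}-W_{t'}^\beta(z')\to0$.
\item Let $\alpha$ be $t_1$-regular at $z$ for some $t_1>t$, and let $|x-z|\le Kr_t$. Then $\alpha+b\varphi$ is $t$-regular at $x$, and $X_t^{\alpha+b\varphi}(x)-X_t^\alpha(z)-b\varphi_x\to0$.
\item Let $\mG$ be generated by the $V_x$ with $x\notin B(z,r_t)$. Every weight $\Theta$ at time $t$ satisfies $\Theta-\EE[\Theta\,|\,\mG]\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:apriori}(ii), in each statement we may replace coarse fields at time $t$ by coarse fields at a time $t'>t$, and let $t'\downarrow t$ at the end. Note that $r_t/r_{t'}\to0$.

(i) By Lemma~\ref{l:apriori}(i), the $L^1$ norm is at most $2b\langle k_{t'}^{z'},\varphi\rangle\le Cb\,r_t^2/r_{t'}^2$.

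(ii) Regularity follows from the gradient bound on $\varphi$. We have $X_t^{\alpha+b\varphi}(x)=s_x+b\varphi_x+W_t^\alpha(x)\circ\vartheta_{b\varphi}$ and $s_x-s_z\to0$. In view of (i), it remains to note that
\[
\EE|W^\alpha_{t'}(x)-W^\alpha_{t'}(z)|\le C\|k_{t'}^x-k^z_{t'}\|_{\ell^1}\le CKr_t/r_{t'}\,.
\]

(iii) We use a convexity argument in the spirit of Aizenman and Wehr \cite{AW}. It suffices to treat $F=\langle\phi,v^\beta\rangle$ with $\phi=k_{t'}^{z'}$. Take $\ve=r_tr_{t'}$ in \eqref{e:moll}. Then $\EE|F^\ve-F|\le\ve\gamma_{t'}\le Cr_t/r_{t'}$. Conditionally on $\mG$, a ground state energy is the infimum of a Gaussian field whose variance is at most $\lambda^2R(0)|B(z,r_t)|$. By the Gaussian Poincar\'e inequality, the same number bounds its conditional variance. Hence $\EE|F^\ve-\EE[F^\ve|\mG]|\le C\lambda r_t^2/\ve\to0$.
\end{proof}

\subsection{The contribution of one scale}

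The next result is an It\^o formula in the scale variable. Its point is that the infinitesimal response in \eqref{e:stein} is traded for the response to a tilt of fixed size $a$.

\begin{proposition}\label{p:ito}
Let $t_1\in(0,T)$, let $\alpha_1,\dots,\alpha_n$ be $t_1$-regular at $z$, and let $\Theta$ be a weight at time $t_1$. Let $f\in C^2(\RR^n)$ have bounded gradient and a bounded Lipschitz Hessian. Put
\[
I(t)=\EE[\Theta f(\bX_t)]\,,\qquad\bX_t=(X_t^{\alpha_i}(z))_{i\le n}\,.
\]
Then $|I'|\le C$ on $[0,t_1]$. Fix $t\in(0,t_1)$ and $a>0$. With the notation \eqref{e:phi}, write $U^i=U^{\alpha_i}$ and $Z^i=U^{\alpha_i+a\varphi}-U^{\alpha_i}\ge0$. Then
\begin{equation}\label{e:ito}
-I'(t)=\frac1{2a}\sum_{i,j}\sum_xk_x\,\EE\big[\Theta\,\partial_{ij}f(\bX_t)\,Y_x^{ij}\big]+o(1)\,,
\end{equation}
for random variables of the form
\begin{equation}\label{e:Y}
Y_x^{ij}=\int_{U_x^j}^{U_x^j+Z_x^j}\Delta\big(u-\ell^{ij}_x(u)\big)\ud u\,,\qquad\ell^{ij}_x(u)\in[U^i_x,\,U_x^i+Z_x^i]\,.
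\end{equation}
\end{proposition}

\begin{proof}
Differentiating the kernel gives
\[
-I'(t)=\frac{16\pi^2r_t^2}{\lambda^2}\sum_i\EE\big[\langle k,Av^{\alpha_i}\rangle\,\Theta\,\partial_if(\bX_t)\big]\,.
\]
The factor $\Theta\,\partial_if(\bX_t)$ is a Lipschitz function of finitely many coarse fields. For fixed $\lambda$, we change $I'(t)$ by as little as we wish if we first smooth the function that defines $\Theta$, and then replace each coarse field $F$ by $F^\ve$ with $\ve$ small. We take $\ve=a/(N\gamma_t)$, with an integer $N=N(\lambda)$ so large that this error, and the $L^1$ norms of the variables $F^\ve-F$, tend to zero.

Now apply \eqref{e:stein}. By \eqref{e:steinbd} and Lemma~\ref{l:heat}, differentiation in a coarse field at time $t'$ contributes at most $Cr_t^2/r_{t'}^2$. This proves that $|I'|\le C$. It also shows that, for $t<t_1$, the derivatives falling on $\Theta$ contribute $o(1)$.

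Write $\Xi_{ij}=\Theta\,\partial_{ij}f(\bX_t)$, and let $\Xi^\ve_{ij}$ be the same expression after the replacements. Put $U^i(b)=U^{\alpha_i+b\varphi}$ and $b_l=la/N$. Since $\ve Gk=b_1\varphi$, the remaining terms are
\[
16\pi^2r_t^2\gamma_t\sum_{i,j}\sum_xk_x\,\frac Na\,\EE\bigg[\Xi_{ij}^\ve\int_{U_x^j(0)}^{U_x^j(b_1)}\Delta\big(u-U^i_x(0)\big)\ud u\bigg]\,.
\]
Here $x$ is restricted to the sites at which both systems carry disorder. The coefficient of each $k_x$ is bounded, and by regularity the other sites have vanishing $k$-mass, so we may drop the restriction. The prefactor tends to $1/2$, by Lemma~\ref{l:heat}.

We apply the measure-preserving map $\vartheta_{b_l\varphi}$ inside the expectation, for each $l<N$. It sends $U^i(b)$ to $U^i(b+b_l)-b_l\varphi$, and the common translation by $b_l\varphi_x$ does not affect the integral. So $N$ times the expectation equals
\begin{equation}\label{e:tele}
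\sum_{l<N}\EE\bigg[\big(\Xi_{ij}^\ve\circ\vartheta_{b_l\varphi}\big)\int_{U_x^j(b_l)}^{U_x^j(b_{l+1})}\Delta\big(u-U^i_x(b_l)\big)\ud u\bigg]\,.
\end{equation}
By monotonicity, the intervals of integration partition $[U_x^j,U^j_x+Z_x^j]$. The sum of the integrals therefore has the form \eqref{e:Y}, and we call it $Y^{ij}_x$.

It remains to replace $\Xi_{ij}^\ve\circ\vartheta_{b_l\varphi}$ by $\Xi_{ij}$ in \eqref{e:tele}. The error is at most
\[
\fd\,\EE\Big[Z_x^j\,\max_l\big|\Xi_{ij}^\ve\circ\vartheta_{b_l\varphi}-\Xi_{ij}\big|\Big]\,.
\]
The variables $Z^j_x$ are bounded in $L^2$, and the maximum is bounded. So it suffices to show that the maximum tends to zero in probability. Let $F=\langle\phi,v^\beta\rangle$ be one of the coarse fields in $\Xi_{ij}$, and put $e(b)=F^\ve\circ\vartheta_{b\varphi}-F$. For each fixed $b$, $e(b)\to0$ in $L^1$, by Lemma~\ref{l:slow}(i) and the choice of $N$. By \eqref{e:moll} and monotonicity, $b\mapsto e(b)+b\langle\phi,\varphi\rangle$ is non-decreasing, and $0\le\langle\phi,\varphi\rangle\le C$. Hence, for each fixed integer $K$,
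\[
\max_l|e(b_l)|\le\max_{0\le m\le K}|e(ma/K)|+Ca/K\,.
\]
Letting $\lambda\to0$ and then $K\to\infty$ completes the proof.
\end{proof}

Since $I'$ is uniformly bounded, errors that vanish for each fixed $t$ also vanish after integration in $t$. We use this whenever we integrate \eqref{e:ito} or apply Gr\"onwall's inequality.

\section{Stable scales and their structure}\label{s:stable}

\subsection{Propagation of stability}

\begin{proof}[Proof of Proposition~\ref{p:prop}]
Let $\alpha_1,\alpha_2$ be $t_1$-regular at $z$, and let $\Theta\ge0$ be a weight at time $t_1$. Write
\[
M_t=X_t^{\alpha_2}(z)-X_t^{\alpha_1}(z)\,,\qquad D=U^2-U^1\,,\qquad I_f(t)=\EE[\Theta f(M_t)]\,.
\]
With $Y=Y^{11}+Y^{22}-Y^{12}-Y^{21}$, formula \eqref{e:ito} reads
\begin{equation}\label{e:ito2}
-I_f'(t)=\frac1{2a}\sum_xk_x\,\EE[\Theta f''(M_t)\,Y_x]+o(1)\,.
\end{equation}
We will take $f=\omega_\delta$. With $\rho=\sqrt{w^2+\delta^2}$, direct differentiation gives
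\begin{equation}\label{e:omega}
|\omega_\delta''(w)|\le C\min(\rho,1/\rho)\,,
\end{equation}
where $C$ does not depend on $\delta$.

\emph{Step 1: there is $\delta_0$ such that $\St(t_1,2,\delta_0)$ holds for all $t_1<T$.} Take $a=1$ and use $|Y_x|\le2\fd(Z^1_x+Z^2_x)$. For a weight $\Xi$ at time $t$, tilt symmetry and Lemma~\ref{l:slow}(i) give
\[
\EE[\Xi Z_x^j]=\varphi_x\EE\Xi+\EE\big[(\Xi-\Xi\circ\vartheta_\varphi)\,(v_x^{\alpha_j}\circ\vartheta_\varphi)\big]=\varphi_x\EE\Xi+o(1)\,.
\]
Choosing $\Xi=\Theta|f''(M_t)|$, we find $|I_f'(t)|\le2\fd\,\EE[\Theta|f''(M_t)|]+o(1)$. For $f=\omega_\delta$ with $\delta\ge1$, \eqref{e:omega} gives $|f''|\le C\delta^{-2}f$. Since $M_0=D_z$, Gr\"onwall's inequality yields
\[
\EE[\Theta\,\omega(D_z)]\le I_f(0)\le e^{CT/\delta^2}I_f(t_1)+o(1)\,.
\]
This proves the claim for large $\delta_0$.

\emph{Step 2: the cubic bound.} Suppose that $\St(t,2\Gamma,\delta)$ holds for some $t\in(0,t_1)$ and $\delta>0$. Put $Z=Z^1+Z^2$. In the integrals \eqref{e:Y}, every argument of $\Delta$ is at most $|D_x|+Z_x$ in absolute value. The constant $\fd$ cancels from $Y^{jj}-Y^{ij}$, and $|\fd-\Delta(w)|\le C\min(1,w^2)$. Therefore
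\[
|Y_x|\le CZ_x\min\big(1,(|D_x|+Z_x)^2\big)\le C\big(\omega(D_x)+\omega(Z^1_x)+\omega(Z^2_x)\big)\,.
\]
Let $|x-z|\le Kr_t$. We apply $\St(t,2\Gamma,\delta)$ at the point $x$ to the three pairs $(\alpha_1,\alpha_2)$ and $(\alpha_j,\alpha_j+a\varphi)$, $j=1,2$. By Lemma~\ref{l:slow}(ii) these pairs are $t$-regular at $x$, and the differences of their coarse fields are $M_t+o(1)$ and $a\varphi_x+o(1)$, respectively. The sites with $|x-z|>Kr_t$ have $k$-mass $O(K^{-2})$, and $\EE|Y_x|$ is bounded. Letting $K\to\infty$ after $\lambda\to0$ in \eqref{e:ito2}, we obtain
\begin{equation}\label{e:cubic}
|I_f'(t)|\le\frac{C\Gamma}a\,\EE\Big[\Theta\,|f''(M_t)|\,\big(\omega_\delta(M_t)+\omega_\delta(a)\big)\Big]+o(1)\,,
\end{equation}
where $C$ depends only on $R$.

\emph{Step 3: adapting the tilt to the size of $M_t$.} Take $f=\omega_{\delta/2}$. Choose a finite Lipschitz partition of unity $(\zeta_l)$ on $\RR$, with all members but one compactly supported, and numbers $a_l>0$ such that
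\[
a_l/4\le\min\big(1,\sqrt{w^2+\delta^2}\big)\le4a_l\qquad\text{on the support of }\zeta_l\,.
\]
Write $f=\sum_lf_l$ with $f_l''=\zeta_lf''$. Each $f_l$ is admissible in Proposition~\ref{p:ito}. By \eqref{e:omega}, $|f_l''|\le Ca_l\zeta_l$. On the support of $\zeta_l$ we also have $\omega_\delta(a_l)\le C\omega_\delta(w)\le8Cf(w)$. Apply \eqref{e:cubic} to $f_l$ with $a=a_l$, and sum over $l$. This gives
\begin{equation}\label{e:gron}
|I_f'(t)|\le C_1\Gamma\,I_f(t)+o(1)\,,
\end{equation}
where $C_1$ depends only on $R$. In particular, it does not depend on $\delta$.

\emph{Step 4: halving $\delta$.} Let $c=(\log2)/C_1$ and $\mathcal J=[t_0,t_0+c/\Gamma]\cap[0,T)$. Suppose that $\St(t,2\Gamma,\delta)$ holds for all $t\in\mathcal J$, and let $t_1\in\mathcal J$. By $\St(t_0,\Gamma,0)$, \eqref{e:gron} and Gr\"onwall's inequality,
\[
\EE[\Theta\,\omega(D_z)]\le\Gamma I_f(t_0)+o(1)\le\Gamma e^{C_1\Gamma(t_1-t_0)}I_f(t_1)+o(1)\le2\Gamma\,\EE[\Theta\,\omega_{\delta/2}(M_{t_1})]+o(1)\,.
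\]
So $\St(t,2\Gamma,\delta/2)$ holds on $\mathcal J$. Starting from Step 1, we obtain $\St(t,2\Gamma,2^{-m}\delta_0)$ on $\mathcal J$ for every $m$. Since $|\omega_\delta-\omega|\le C\delta$, the proposition follows.
\end{proof}

\subsection{Identifying the limit}

\begin{proof}[Proof of Proposition~\ref{p:closure}]
Constants in this proof may depend on $\Gamma$. For $t\in(0,t_0]$, define the \emph{reference systems} $\pi_w=(B(z,r_t),w)$, which carry no disorder outside the ball. They are $t$-regular at every $x$ with $|x-z|\le(1-\lambda)r_t$. By \eqref{e:var} and Lemma~\ref{l:heat},
\begin{equation}\label{e:ref}
\EE|X_t^{\pi_w}(x)-w|^2\le C\lambda^2\,.
\end{equation}
For Lipschitz $f$ put
\[
\mT^\lambda_tf(\bw)=\EE f\big(U_z^{\pi_{w_1}},\dots,U_z^{\pi_{w_n}}\big)\,,\qquad\mT_0^\lambda f=f\,.
\]
This does not depend on $z$. By Lemma~\ref{l:apriori}(i), it is Lipschitz in $\bw$, uniformly in $\lambda$ and $t$.

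\emph{Step 1: the surroundings act only through the coarse field.} We claim that, in the setting of \eqref{e:markov},
\begin{equation}\label{e:markovl}
\EE\big[\Theta\,\big(f(\bU)-\mT^\lambda_tf(\bX_t)\big)\big]\to0\,.
\end{equation}
This is trivial for $t=0$. For $t>0$, fix $h\in(0,1)$, and let $\zeta_w$, $w\in h\ZZ$, be the partition of unity by tent functions supported on $[w-h,w+h]$. We have $|b|\le h+2h^{-2}\omega(b)$ for all $b$. Apply $\St(t,\Gamma,0)$ to the pair $(\pi_w,\alpha_i)$ with the weight $\zeta_w(X^{\alpha_i}_t(z))$, and use \eqref{e:ref}. This gives
\[
\EE\big[\zeta_w(X_t^{\alpha_i}(z))\,|U_z^{\alpha_i}-U_z^{\pi_w}|\big]\le(1+2\Gamma)\,h\,\EE\zeta_w(X_t^{\alpha_i}(z))+o(1)\,.
\]
Let $\Theta_\bw=\Theta\prod_i\zeta_{w_i}(X^{\alpha_i}_t(z))$. By the $L^2$ bounds, we may discard the grid points with $|\bw|>K$ at a cost $O(1/K)$. Hence
\[
\EE[\Theta f(\bU)]=\sum_{|\bw|\le K}\EE\big[\Theta_\bw\,f\big(U_z^{\pi_{w_1}},\dots,U_z^{\pi_{w_n}}\big)\big]+O(h+1/K)+o(1)\,.
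\]
The reference ground states are independent of $\mG$ and bounded in $L^2$. By Lemma~\ref{l:slow}(iii), each summand equals $\EE[\Theta_\bw]\,\mT_t^\lambda f(\bw)+o(1)$. The sum is therefore $\EE[\Theta\,\mT_t^\lambda f(\bX_t)]+O(h+1/K)+o(1)$, and \eqref{e:markovl} follows.

\emph{Step 2: compactness and regularity.} Let $p_t^\lambda(w)=\EE R'(U_z^{\pi_w}-U_z^{\pi_0})$ for $t>0$, and $p_0^\lambda=R'$. These functions are bounded and $\fd$-Lipschitz. By tilt symmetry, for $f=R'(x_2-x_1)$ we have $\mT^\lambda_tf(w_1,w_2)=p_t^\lambda(w_2-w_1)$.

Let $t<t_1\le t_0$. For the reference pair $(\pi_0,\pi_w)$ of time $t_1$, let $M_t$ be the difference of the coarse fields at $z$. By \eqref{e:markovl}, \eqref{e:ref} and Lemma~\ref{l:apriori}(ii),
\begin{equation}\label{e:semi}
p_{t_1}^\lambda(w)=\EE\,p_t^\lambda(M_t)+o(1)\,,\qquad\EE|M_t-w|^2\le4\fd(t_1-t)+o(1)\,.
\end{equation}
So the functions $p^\lambda_t$ are asymptotically equicontinuous in $t$. We pass to a subsequence along which $p_t^\lambda\to p_t$ locally uniformly for every $t\le t_0$, with $p$ jointly continuous.

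Apply \eqref{e:markovl} to $(\pi_0,\pi_w)$ at the points $x$ with $|x-z|\le(1-\lambda)r_t$. These make up all but a vanishing fraction of $S=B(z,r_t)$. By Lemma~\ref{l:apriori}(iii), any vague limit point $\mu_t$ of $\mu^S$ satisfies
\[
-p_t(w)=\int\frac{\sin qw}q\,\mu_t(\mathrm dq)\,.
\]
On the other hand, $|R'(b)+\fd b|\le C\omega(b)$ and $\EE[U_z^{\pi_w}-U_z^{\pi_0}]=w$. So $\St(t,\Gamma,0)$ gives $|p_t(w)+\fd w|\le C|w|^3$. Dividing by $w$ and letting $w\to0$, we find $\mu_t(\RR)=\fd$. Then $\int(w-q^{-1}\sin qw)\ud\mu_t\le Cw^3$ for $w>0$, and Fatou's lemma gives $\int q^2\ud\mu_t\le C$.

Put $\Delta_t=-p_t'$, which is the Fourier transform of $\mu_t$. We have shown that $p_t\in C^3$, with derivatives bounded uniformly in $t$. Hence $p'$ and $p''$ are jointly continuous, and $\mu_t$ is weakly continuous.

\emph{Step 3: the generator.} Consider Proposition~\ref{p:ito} with $t_1\le t_0$, $\Theta=1$ and $a\le1$. As $\Delta$ is bounded and Lipschitz,
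\[
Y_x^{ij}=R'(U_x^j-U_x^i)-R'(U_x^j+Z_x^j-U_x^i)+O\big(Z_x^j\min(1,Z_x^i)\big)\,.
\]
The error is bounded by a multiple of $\sum_m\min(Z^m_x,(Z^m_x)^2)$, and $\min(b,b^2)\le ab+2a^{-1}\omega(b)$ for $b\ge0$. For $|x-z|\le Kr_t$, Lemma~\ref{l:slow}(ii) and $\St(t,\Gamma,0)$ therefore bound its expectation by $Ca^2+o(1)$.

For the two main terms we use \eqref{e:markovl} at the point $x$, with the weight $\Xi=\partial_{ij}f(\bX_t)$ and the pairs $(\alpha_i,\alpha_j)$ and $(\alpha_i,\alpha_j+a\varphi)$. Write $X^i=X_t^{\alpha_i}(z)$. By Lemma~\ref{l:slow}(ii),
\begin{align*}
\EE[\Xi\,Y_x^{ij}]&=\EE\big[\Xi\,\big(p_t(X^j-X^i)-p_t(X^j-X^i+a\varphi_x)\big)\big]+O(a^2)+o(1)\\
&=a\varphi_x\,\EE\big[\Xi\,\Delta_t(X^j-X^i)\big]+O(a^2)+o(1)\,.
\end{align*}
We insert this in \eqref{e:ito}, use $\langle k,\varphi\rangle=1$, and let $K\to\infty$ and then $a\to0$. Defining $\mL_t$ from $\Delta_t$ as in Section~\ref{s:wild}, we get $-I'(t)=\EE\mL_tf(\bX_t)+o(1)$. After integration,
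\begin{equation}\label{e:FP}
\EE f(\bX_t)=\EE f(\bX_{t_1})+\int_t^{t_1}\EE\,\mL_sf(\bX_s)\ud s+o(1)\,.
\end{equation}

\emph{Step 4: the flow equation.} Let $y_t=\fd-\Delta_t$, so that $y_t'=p_t''$. Apply \eqref{e:FP} to the reference pair of time $t_1$ and to $f=p_t(x_2-x_1)$, which is admissible by Step 2. By \eqref{e:semi} and \eqref{e:ref},
\[
p_{t_1}(w)-p_t(w)=\int_t^{t_1}\EE\big[y_s(M_s)\,y_t'(M_s)\big]\ud s+o(1)\,.
\]
Let $\lambda\to0$, divide by $t_1-t$, and let $t_1\downarrow t$. By \eqref{e:semi} and joint continuity, $p_t(w)$ has the right derivative $y_t(w)y_t'(w)$ in $t$. This derivative is continuous, so $p_t=R'+\int_0^ty_sy_s'\ud s$. One differentiation in $w$ gives \eqref{e:FRG}. Thus $(\Delta_t)$ is a smooth solution on $[0,t_0]$. By Lemma~\ref{l:wild}, it does not depend on the subsequence.

\emph{Step 5: the law.} Apply \eqref{e:FP} to the reference systems $\pi_{w_1},\dots,\pi_{w_n}$ of time $t_1$. By Lemma~\ref{l:apriori}(ii), along a further subsequence the laws of $\bX_{t_1-s}$ converge, for all $s\in[0,t_1]$, to a weakly continuous curve of probability measures. This curve starts at $\delta_\bw$ and solves the Fokker--Planck equation for $\mL_{t_1-s}$.

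We now use the superposition principle \cite[Theorem 2.6]{Fig}: a weakly continuous probability solution of a Fokker--Planck equation with bounded coefficients is the family of marginals of a solution of the associated martingale problem. That problem is well posed, by Section~\ref{s:wild}. So the law of $\bX_0$ converges to that of $B_{t_1}$. By the uniform $L^2$ and Lipschitz bounds, $\mT_{t_1}^\lambda f\to\mT_{t_1}f$ locally uniformly. Now \eqref{e:markovl} gives \eqref{e:markov}, and $p_t(w)=-\int_0^w\Delta_t$ is \eqref{e:TR}.
\end{proof}

\appendix
\section{Appendix}

\subsection{On the heat kernel}

\begin{lemma}\label{l:heat}
Let $1\le r\le L$, $k^z=e^{-(r^2-1)A}\delta_z$ and $\gamma=\langle k^z,Gk^z\rangle$. Then $k^z\ge0$, $\|k^z\|_{\ell^1}\le1$, and
\begin{gather*}
\sum_{|x-z|>Kr}k^z_x\le CK^{-2}\,,\qquad\|k^x-k^z\|_{\ell^1}\le C|x-z|/r\,,\\
0\le Gk^z\le Cr^{-2}\,,\qquad|(Gk^z)_x-(Gk^z)_y|\le C|x-y|r^{-3}\,,\qquad c\le r^2\gamma\le C\,.
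\end{gather*}
If $r\to\infty$ and $r/L\to0$, then $r^2\gamma\to1/(32\pi^2)$. Finally, $\|G\delta_z\|^2\le C\log L$, and under \eqref{e:weak} we have $\lambda^2\|Gk_t^z\|^2\to T-t$ for $t\in[0,T)$.
\end{lemma}

\begin{proof}
The kernel of $e^{-\sigma A}$ is $e^{-\sigma/L^2}$ times the periodisation of the transition function of simple random walk on $\ZZ^4$, with rate one per edge. The first line follows from Chebyshev's inequality and the standard $\ell^1$ gradient bound for this walk.

By Fourier series, the kernel is at most $Ce^{-\sigma/L^2}((1+\sigma)^{-2}+L^{-4})$, and its gradient is at most $C(1+\sigma)^{-5/2}$. On the diagonal it is at least $c\,e^{-\sigma/L^2}(1+\sigma)^{-2}$, and it is asymptotic to $(4\pi\sigma)^{-2}$ when $1\ll\sigma\ll L^2$. We insert these bounds in
\[
Gk^z=\int_{r^2-1}^\infty e^{-\sigma A}\delta_z\ud\sigma\,,\qquad\gamma=\int_{2r^2-2}^\infty e^{-\sigma A}(z,z)\ud\sigma\,.
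\]
This gives the second line and the limit of $r^2\gamma$. The derivative of $\|Gk^z\|^2$ with respect to $\log r$ is $-4r^2\gamma$, and $\|Gk^z\|^2\le C$ when $r=L$. The last two claims follow by integration.
\end{proof}

\subsection{Proof of Lemma \ref{l:ibp}}\label{a:ibp}

We work at inverse temperature $\kappa\ge1$ and then let $\kappa\to\infty$. For a system $\alpha$, let $\varrho^\alpha\propto e^{-\kappa H^\alpha}$ be the Gibbs density in the variable $U$. Write $\langle\cdot\rangle_\alpha$ for the corresponding average, and $\mE_\kappa^\alpha=-\kappa^{-1}\log\int e^{-\kappa H^\alpha}$. Let $\Phi_\kappa$ denote $\Phi$ evaluated at the free energies $\mE^{\beta_j}_\kappa$.

For fixed $b\in\RR$ we have $\EE[V_x'(b)V_x(u)]=R'(b-u)$. Gaussian integration by parts therefore reads $\EE[V_x'(b)F]=\EE[\mathcal D_bF]$, where $\mathcal D_b$ is the derivative in the direction that adds the bounded function $R'(b-\cdot)$ to $V_x$. We compute
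\begin{align*}
\mathcal D_b\varrho^\alpha(U)&=-\kappa\lambda\,\varrho^\alpha(U)\big(R'(b-U_x)-\langle R'(b-\tilde U_x)\rangle_\alpha\big)\,,\\
\mathcal D_b\mE_\kappa^{\beta_j}&=\lambda\,\mathbf 1_{x\in S_j}\,\langle R'(b-\tilde U_x)\rangle_{\beta_j}\,,
\end{align*}
where $\tilde U$ is the variable that is averaged. Take $F=\varrho^\alpha(U)\Phi_\kappa$ and $b=U_x$, and integrate over $U$.

Since $R'(0)=0$, the derivative of $\varrho^\alpha$ contributes $\kappa\lambda\Phi_\kappa$ times the average of $R'(U_x-\tilde U_x)$ over two independent samples from $\varrho^\alpha$. This average vanishes, because $R'$ is odd. We are left with
\[
\EE\big[\langle V_x'(U_x)\rangle_\alpha\,\Phi_\kappa\big]=\lambda\sum_{j\,:\,x\in S_j}\EE\big[\partial_j\Phi_\kappa\,\langle R'(U_x-\tilde U_x)\rangle_{\alpha\otimes\beta_j}\big]\,.
\]

With constants depending on $\lambda$, $L$ and $s$, we have $H^\alpha(v)\ge c\|v\|^2-C\mathcal N^2$ everywhere, and $H^\alpha\le C\mathcal N$ on the unit ball. So the free energies and all Gibbs moments are bounded by powers of $\mathcal N$, uniformly in $\kappa\ge1$. This justifies the use of Fubini's theorem above. As $\kappa\to\infty$, the free energies converge to the ground state energies, and the Gibbs measures concentrate on the almost surely unique minimisers. Dominated convergence gives the lemma. \qed

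\end{document}
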